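\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{pretheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conditions}{Conditions}[section]

\newcommand{\dT}{\delta_{T^*}}
\newcommand{\dL}{\delta_{L^*}}
\newcommand{\one}{\mathbf 1}

\title{Beyond the double lattice:\\ quasiperiodic optimal packings of $K$ and $-K$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that double lattices are not always optimal among packings of the plane by translates of a convex body $K$ and of $-K$. We solve this packing problem for an open set of bodies with threefold symmetry. The optimum is built from Sturmian sequences whose slope varies with $K$, and for a typical body in the set no periodic packing attains it. As a consequence we answer a question of A.~Bezdek and W.~Kuperberg in three dimensions.
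\end{abstract}

\section{Introduction}

This work started from the question of how far the optimality of the double lattice extends. Kuperberg and Kuperberg \cite{KK90} found the densest double lattice packing of an arbitrary planar convex body $K$. Kallus and Kusner \cite{KK16} proved that, for polygons outside some exceptional cases, it cannot be improved by a small perturbation, and Hales and Kusner \cite{HK16} proved that it is globally optimal for the regular pentagon. A global theorem for all bodies is impossible if arbitrary rotations are allowed, since some convex tiles need them. The natural setting for such a theorem is the class of packings that use the same motions as a double lattice, namely translations and point reflections.

Following \cite{BK13,Kal15}, write $\dT(K)$ for the largest density of a packing by translates of $K$ and $-K$, and $\dL(K)$ for the largest density of a double lattice packing. There is good reason to expect the two to agree. By the theorem of Rogers \cite{Rog51} and L.~Fejes T\'oth \cite{FT50}, no packing by translates of a planar convex body is denser than the best lattice packing. In particular $\dT(K)=\dL(K)$ when $K$ is centrally symmetric. We know of no earlier counterexample to this equality in the plane, and Bezdek and Kuperberg \cite[Section 4]{BK13} pose it as an open problem for convex bodies in $\mathbb R^3$.

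Behind this lies the older question of when a densest packing can be taken to be periodic \cite{FKK98}. Without convexity the answer can be negative, as shown by Schmitt's star-shaped disk \cite{Sch91} and by the aperiodic monotile \cite{SMKG24}. Those shapes are designed so that their boundaries enforce matching rules.

We show that adding point reflections destroys both the Rogers theorem and periodicity, for convex bodies, and in a way that survives perturbation. Our bodies are close to a regular hexagon. Their optimal packings are triangular lattices modulated by three Sturmian sequences \cite{MH40} of a common slope $\alpha$. This combinatorial pattern appears, under the name of a Sturmian lattice, in work of Akiyama, Hamada, and Ito on aperiodic tile sets \cite{AHI25}. Here the slope is selected by the optimization. The contacts fix the small angles by which the triangles of centers are turned, and $\alpha$ is the proportion for which these turns cancel on average.

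\begin{pretheorem}
Among planar convex bodies with threefold rotational symmetry there is a nonempty open set $\mathcal U$, containing dodecagons, and a continuous, nowhere locally constant function $\alpha\colon\mathcal U\to(0,1)$ with the following properties.
\begin{enumerate}
\item For every $K\in\mathcal U$, a Sturmian packing of slope $\alpha(K)$ is densest among all packings by translates of $K$ and $-K$.
\item Some periodic packing attains $\dT(K)$ if and only if $\alpha(K)$ is rational.
\item If $\alpha(K)$ is irrational, then $\dT>\dL$ both for $K$ and for the prism $K\times[0,1]$, and no periodic packing attains $\dT$ for the prism either.
\end{enumerate}
The slope is irrational on a residual subset of $\mathcal U$, which includes dodecagons.
\end{pretheorem}

All packings in this paper consist of translates of a body and of its negative. We make no claim about packings that use other rotations. Section 2 gives sufficient conditions for a Sturmian packing to be optimal, and Section 3 verifies them and deduces the theorem.

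\section{Theoretical Preparations}

\subsection{Contact profiles}

We work in the plane $\Pi=\{x\in\mathbb R^3:x_1+x_2+x_3=0\}$, with the Euclidean norm of $\mathbb R^3$ and the area element $dx_1\,dx_2$. The index $j$ is taken modulo $3$, and $\one=(1,1,1)$. The cyclic shift of coordinates is a rotation by $2\pi/3$, and \emph{threefold symmetric} means invariant under it. The regular hexagon $H=\{x\in\Pi:|x_j|\le1 \text{ for all } j\}$ has area $|H|=3$. Put
\[
\begin{aligned}
e_1&=(2,-1,-1), & e_2&=(-1,2,-1), & e_3&=(-1,-1,2),\\
\tau_1&=(0,1,-1), & \tau_2&=(-1,0,1), & \tau_3&=(1,-1,0).
\end{aligned}
\]
Let $\Gamma=\Pi\cap\mathbb Z^3$. The map $x^0(i)=(i_2-i_3,\,i_3-i_1,\,i_1-i_2)$ takes $\tau_j$ to $e_j$, and the hexagons $x^0(i)+H$, $i\in\Gamma$, tile $\Pi$.

A pair $(i,i+\tau_j)$ in $\Gamma$ is a \emph{$j$-edge}. The region between the lines $i_j=n$ and $i_j=n+1$ is the \emph{strip $n$ of family $j$}. The edge $(i,i+\tau_j)$ crosses the strip $i_{j+1}$ of family $j+1$ and the strip $i_{j+2}-1$ of family $j+2$. We always list the two strips in this order. Any two strips of different families are crossed by exactly one common edge.

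We write the members of a packing as $x_v+2\sigma_vK$, with $\sigma_v=\pm\frac12$. A packing is \emph{periodic} if it is invariant under a full-rank lattice of translations. Two members $v,w$ with $\sigma_w-\sigma_v=d$ have disjoint interiors if and only if $x_w-x_v\notin\operatorname{int}C_d$, where
\[
C_{-1}=2K,\qquad C_0=K-K,\qquad C_1=-2K.
\]

Fix small parameters $\varepsilon,b>0$ and a slope $\alpha$, and put $r=1-2\alpha$. For $K$ close to $H$, define the \emph{contact profiles} $\Psi_d$ by
\begin{equation}\label{eq:profile}
\max\{x_1:x\in C_d,\ x_2-x_3=\varepsilon(r+t)\}=2-\varepsilon d/3-\varepsilon b\,\Psi_d(t),\qquad |\varepsilon t|\le\tfrac12 .
\end{equation}
They are convex functions. We will compare them with
\begin{equation}\label{eq:phi}
\begin{gathered}
\Phi_{-1}(t)=\max(-9t,\,7t-14),\qquad \Phi_1(t)=\max(7t,\,-5t-\tfrac{13}2),\\
\Phi_0(t)=\max(-5t-5,\,7t-7).
\end{gathered}
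\end{equation}
In each row of Table~\ref{tab:types}, $\Phi_d(k+\mu)=m\mu$ for $|\mu|\le\frac12$.

\begin{table}[h]
\[
\begin{array}{c|rrr}
(\ell,\ell') & d & k & m\\\hline
(0,0) & 0 & -1 & -5\\
(1,1) & 0 & 1 & 7\\
(0,1) & -1 & 0 & -9\\
(1,0) & 1 & 0 & 7
\end{array}
\]
\caption{\label{tab:types}The four types of contact. In terms of the labels, $d=\ell-\ell'$, $k=\ell+\ell'-1$, and $m=-5+12\ell-4\ell'+4\ell\ell'$. The four values of $m$ sum to zero.}
\end{table}

\begin{conditions}\label{cnd}
The following are imposed with a tolerance $\kappa>0$.
\begin{enumerate}
\item $K$ is convex and threefold symmetric, $(1-\varepsilon)H\subseteq K\subseteq(1+\varepsilon)H$, and $|r|\le\kappa$.
\item $|\Psi_d(t)-\Phi_d(t)|\le\kappa$ for all $d$ and all $|\varepsilon t|\le\frac12$.
\item In each row of Table~\ref{tab:types}, $|\Psi_d(k+\mu)-m\mu|\le\kappa|\mu|$ for $|\mu|\le\frac14$.
\end{enumerate}
\end{conditions}

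\begin{theorem}\label{thm:main}
There are absolute constants $\kappa,\varepsilon_0,\beta>0$ such that, if $\varepsilon\le\varepsilon_0$, $b\le\beta\varepsilon$, and Conditions~\ref{cnd} hold, then $\dT(K)=|K|/3$. This density is attained by a periodic packing if and only if $\alpha$ is rational.
\end{theorem}

The proof takes the rest of this section. We always assume $b\le\varepsilon$. The letter $C$ and the notation $O(\cdot)$ refer to absolute constants, unless a subscript shows a dependence.

Suppose that $x_w-x_v=e_j+\varepsilon u$ with $|\varepsilon u|\le\frac1{10}$. To the pair $(v,w)$ we attach the numbers
\[
d=\sigma_w-\sigma_v,\qquad s=u_j+d/3,\qquad t=u_{j+1}-u_{j+2}.
\]
Thus $s$ measures separation and $t$ measures sliding. By \eqref{eq:profile} and symmetry, the two bodies have disjoint interiors if and only if
\begin{equation}\label{eq:gap}
g:=s+b\,\Psi_d(t-r)\ge0 .
\end{equation}
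When some bodies are indexed by points $i\in\Gamma$, we use the \emph{lift}
\[
z(i)=\varepsilon^{-1}\bigl(x_i-x^0(i)\bigr)+\tfrac13\sigma_i\one\in\mathbb R^3 .
\]
It satisfies $z_1+z_2+z_3=\sigma$. Along a $j$-edge, $z_j$ increases by $s$ and $z_{j+1}-z_{j+2}$ increases by $t$.

\subsection{Sturmian packings}\label{sec:sturm}

Choose $\zeta\in\Pi$ such that no $\alpha n+\zeta_j$, $n\in\mathbb Z$, is an integer. With braces denoting the fractional part, put
\[
z_j(i)=\tfrac12-\{\alpha i_j+\zeta_j\},\qquad \sigma_i=\sum_jz_j(i),\qquad x_i=x^0(i)+\varepsilon\bigl(z(i)-\tfrac13\sigma_i\one\bigr)\qquad(i\in\Gamma).
\]
The three fractional parts add up to $1$ or $2$, so $\sigma_i=\pm\frac12$. We call the family $x_i+2\sigma_iK$, or any similar image of it, a \emph{Sturmian packing} of slope $\alpha$.

Let us check that it is a packing. Across a strip of family $j$, the function $z_j$ increases by $\ell-\alpha$ for some label $\ell\in\{0,1\}$. An edge crossing strips with labels $\ell,\ell'$ therefore has
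\[
s=0,\qquad d=\ell-\ell',\qquad t-r=\ell+\ell'-1 .
\]
By the third condition, $g=0$, so adjacent bodies touch. Nonadjacent bodies are disjoint when $\varepsilon$ is small. The density is $|K|/3$, and the packing is periodic if $\alpha$ is rational.

\subsection{Links and defects}

We turn to the upper bound. Let $\eta$ be a small constant, and let $\varepsilon$ be small in terms of $\eta$. Given a packing, put $y_v=x_v/(1-\varepsilon)$. The hexagons $y_v+H$ then form a packing.

\begin{definition}
Two bodies $v,w$ are \emph{neighbors} if $|y_w-y_v\mp e_j|<\eta$ for some $j$ and some sign. A \emph{triangle} is a triple of mutual neighbors. A pair of neighbors lying in two triangles is a \emph{link}. We orient it so that $y_w-y_v$ is near $e_j$, call it a $j$-link, and write $w=S_jv$. A \emph{defect} is a pair $(v,j)$ for which $S_jv$ is undefined.
\end{definition}

Each $S_j$ is an injective partial map. Assume for now that the packing is periodic, with $N$ bodies and $D$ defects in a fundamental domain of area $A$. All sums and counts are taken modulo the periods.

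\begin{lemma}\label{lem:area}
There is $c=c(\eta)>0$ such that
\[
A-3N\ge cD+\varepsilon\sum_{\rm links}\bigl(s-C\eta|s|\bigr)+\frac{\varepsilon^2}{12}\sum_{\rm links}(t^2-d^2).
\]
\end{lemma}

\begin{proof}
We first estimate the area left uncovered by the hexagons $y_v+H$. In a triangle of centers, replace each side with $y_w-y_v$ near $e_j$ by the broken line through $y_v$, $y_v+e_j/2$, $y_w-e_j/2$, $y_w$. This line is symmetric about its midpoint, so the area is unchanged. The resulting polygon meets each of the three hexagons in a kite of area $\frac12$. Call the rest of it the \emph{hole} of the triangle.

The hole lies within $O(\eta)$ of the three half-edges at a vertex of a hexagonal tiling. A fixed neighborhood of these half-edges is covered by the three hexagons up to area $O(\eta)$. Hence there is an absolute $\rho>0$ such that no fourth hexagon comes within $\rho$ of the hole. Every point of a hole is within $O(\eta)$ of two of its hexagons, so two holes can meet only if their triangles share a side. In that case they lie on opposite sides of the broken line. The holes are therefore uncovered and do not overlap.

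Call a side of a hexagon \emph{free} if there is no neighbor across it. For small $\rho$, the $\rho$-neighborhood of a free side meets no hole. Indeed, the triangle of such a hole would have to contain the hexagon, and it would then be situated at a vertex not on the free side.

This neighborhood contains uncovered area at least some $c_1(\eta)>0$. Otherwise compactness would give a packing that covers it completely. Another hexagon would then lie along the free side, shifted by a nonzero amount. One of its vertices would be interior to the side, leaving an angle of $\pi/3$ that no hexagon can fill.

If $(v,j)$ is a defect, then either $v$ or its neighbor in direction $e_j$ has a free side. So the uncovered area outside the holes is at least $c_2(\eta)D$. Let $N_\Delta$ be the number of triangles, and let $|\Delta|$ be the area of a triangle measured between the points $x_v$. Scaling back, we have shown
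\[
A\ge\sum_\Delta|\Delta|+(1-\varepsilon)^2\bigl(\tfrac32(2N-N_\Delta)+c_2D\bigr).
\]
There are $3N-D$ links, so $0\le2N-N_\Delta\le D$. For small $\varepsilon$ we obtain
\begin{equation}\label{eq:tri}
A-3N\ge\sum_\Delta\bigl(|\Delta|-\tfrac32\bigr)+\tfrac12c_2D .
\end{equation}

The oriented sides of a triangle are three vectors $e_j+\varepsilon u^{(j)}$ with sum zero. Let $d_j,s_j,t_j$ be their data, and let $n_j=s_j-d_j/3$. We have $\sum d_j=0$, and the closing condition reads $t_{j+1}-t_{j+2}=3n_j-(n_1+n_2+n_3)$. Expanding the determinant gives
\[
2|\Delta|=3+\varepsilon\sum_js_j+\varepsilon^2\Bigl(\tfrac1{12}\sum_j(t_j^2-9n_j^2)+\tfrac13\bigl(\sum_jn_j\bigr)^2\Bigr).
\]
Since $9n_j^2=d_j^2-6d_js_j+9s_j^2$ and $\varepsilon|s_j|=O(\eta)$, it follows that
\[
|\Delta|-\tfrac32\ge\tfrac12\sum_j\Bigl(\varepsilon(s_j-C\eta|s_j|)+\frac{\varepsilon^2}{12}(t_j^2-d_j^2)\Bigr).
\]
Insert this in \eqref{eq:tri}. Each link occurs twice. There are at most $D$ other sides, and each contributes at least $-C\varepsilon$, because the disjointness of the hexagons gives $n_j\ge-2$. Their contribution is absorbed in $\frac12c_2D$.
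\end{proof}

\subsection{The quadratic term}

The last sum in Lemma~\ref{lem:area} has terms of both signs. We bound it by comparing each dyadic scale with the next. From now on $L$ ranges over $1,2,4,\dots$. An \emph{$L$-segment} is a chain of $L$ consecutive $j$-links, for one $j$. We write $T$ and $U$ for the sums of $t$ and of $d$ along it. Note that $|U|\le1$.

\begin{lemma}\label{lem:scales}
There is an absolute constant $T_0$ with the following property. Call a segment \emph{skew} if $|T|>T_0$, and let $N_L$ be the number of skew $L$-segments. Then, for small $\varepsilon$,
\[
\sum_{\rm links}\bigl(\min(t^2,T_0^2)-d^2\bigr)\ge\sum_L\frac{N_L}{L^2}-C\Bigl(D+\sum_{\rm links}|s|\Bigr).
\]
\end{lemma}

\begin{proof}
Until $T_0$ is chosen, our constants do not depend on it. Let $F(T)=\min(T^2,T_0^2)$ and
\[
Q_L=L^{-2}\sum_{L\text{-segments}}\bigl(F(T)-U^2\bigr).
\]
We must bound $Q_1$, and clearly $Q_L\to0$ as $L\to\infty$.

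Consider the $2L$-segment with direction $j$ and center $v$, when it exists. Let $T,U$ and $T',U'$ belong to its second and first halves. Put $X_j(v)=T-T'$, $Y_j(v)=U-U'$, and
\[
E_j(v)=\tfrac12\bigl(F(T)+F(T')\bigr)-\tfrac14F(T+T')-\tfrac14Y_j(v)^2 .
\]
At most $LD$ of the $L$-segments fail to be first halves, and at most $LD$ fail to be second halves. Hence
\begin{equation}\label{eq:step}
L^2(Q_L-Q_{2L})\ge\sum_{v,j}E_j(v)-LD .
\end{equation}
If one of the halves is skew, then $E_j(v)\ge T_0^2/4-1$. If neither is, then $E_j(v)\ge\frac14(X_j^2-Y_j^2)\ge-1$.

Call $v$ \emph{regular} if every sequence of at most two steps $S_j^{\pm L}$ from $v$ is defined, and each step runs along a segment that is not skew and has $\sum|s|\le1$. Since the $S_j$ are injective, the number of irregular bodies is $O(R_L)$, where
\[
R_L=N_L+LD+L\sum_{\rm links}|s| .
\]
Each of these steps from a regular body moves the center by $\pm Le_j+O(\varepsilon T_0)$. Distinct centers are at distance at least $1$. So, for small $\varepsilon$, the steps close up into a hexagonal wheel with six spokes and six rim segments. Index its vertices by $0$ and $\pm L\tau_j$, and let $z$ be the lift. Let $h(v)\le12$ be the sum of $|s|$ over the twelve segments, so that $\sum_vh(v)=O(R_L)$.

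Up to $O(h(v))$, the function $z_j$ is constant on each of the lines $i_j=-L,0,L$ of the wheel. Put
\[
B_j(v)=z_j(-L\tau_{j+1})+z_j(-L\tau_{j+2})-2z_j(0).
\]
With an error $O(h(v))$, the second difference of $z_j$ is zero in direction $j$ and is $B_j(v)$ in the other two directions. Now $X_j$ and $Y_j$ are the second differences of $z_{j+1}-z_{j+2}$ and of $z_1+z_2+z_3$ in direction $j$. Therefore
\[
X_j=B_{j+1}-B_{j+2}+O(h),\qquad Y_j=B_{j+1}+B_{j+2}+O(h).
\]
Since $|Y_j|\le2$, all the $B_j$ are $O(1)$, and
\[
\sum_j(X_j^2-Y_j^2)=-2\sum_jB_jY_j+O(h).
\]
If $v$ and $w=S_j^Lv$ are both regular, the two rim vertices used in $B_j(v)$ also lie on the wheel of $w$. Thus $B_j(w)=B_j(v)+O(h(v)+h(w))$. The quantity $Y_j$ is the difference of two consecutive values of the bounded quantity $U$. Summation by parts along $S_j^L$ then gives
\[
\sum_{v\text{ regular}}B_j(v)Y_j(v)=O(R_L).
\]

Returning to \eqref{eq:step}, we have
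\[
L^2(Q_L-Q_{2L})\ge\tfrac14T_0^2(N_L-LD)-CR_L .
\]
Choose $T_0$ with $T_0^2/4\ge C+1$, divide by $L^2$, and sum over $L$, using $\sum_L1/L=2$.
\end{proof}

\subsection{The linear term}

We now use the shape of the contact profiles. Call a link \emph{exact} if $s=0$ and $(d,t-r)$ is one of the four pairs $(d,k)$ in Table~\ref{tab:types}.

Let $M$ be a power of $2$. A \emph{patch} at $v$ is a map from the hexagon $\{i\in\Gamma:|i_j|\le2M\text{ for all }j\}$ to the bodies that takes $0$ to $v$ and $j$-edges to $j$-links. Its \emph{axis} is the $2M$-segment from $-M\tau_1$ to $M\tau_1$. The strips with $-M\le n<M$ are \emph{central}, and so are the $12M^2$ edges that cross two central strips. Give the central edges weight $w_e=1$ and the other edges weight $w_e=1/M$. For $0<\theta\le\frac12$, put
\[
W(v)=\sum_ew_e\bigl(s_e-\theta|s_e|\bigr).
\]

\begin{lemma}\label{lem:patch}
There are absolute constants $\kappa,\theta,M$ such that, for small $b$, every patch whose axis is not skew has $W(v)\ge0$. Equality holds only if all its links are exact.
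\end{lemma}

\begin{proof}
We will choose a small constant $\gamma\le\frac18$, then make $\xi=\kappa+\theta+1/M$ small in terms of $\gamma$, and finally make $b$ small in terms of $M$. Let $S=\sum_e|s_e|$, summed over the patch.

\emph{Reduction to three sequences.}
The function $z_j$ varies by at most $S$ on each line $i_j=n$. Pick one of its values on each line, and let $p_j(n)$ be the increment of these values across the strip $n$. An edge crossing strips with increments $p,p'$ has
\begin{equation}\label{eq:pp}
d=p-p'+O(S),\qquad t=p+p'+O(S).
\end{equation}
Any two central strips of different families share an edge of the patch, and every strip of the patch shares an edge with a central strip. So any two increments differ by $O(1+S)$. As the axis is not skew, all increments and all values of $t$ are $O(1+S)$. By \eqref{eq:gap}, each $s_e\ge-Cb(1+S)$, and hence
\[
W(v)\ge S/(2M)-O_M\bigl(b(1+S)\bigr).
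\]
This is positive unless $S=O_M(b)$. We may therefore assume $S\le1/M$.

Round each increment to the nearest element of $p_1(0)+\mathbb Z$. This changes it by $O(S)$. Now \eqref{eq:pp} still holds, and $d=p-p'$ exactly. Let $\bar p_j$ be the mean of $p_j$ over the central strips. Summing $d$ from $-M\tau_j$ to $M\tau_j$ gives $2M|\bar p_{j+1}-\bar p_{j+2}|\le1$. Summing $t$ along the axis gives $\bar p_2+\bar p_3=O(1/M)$. Thus
\begin{equation}\label{eq:mean}
\bar p_j=O(1/M)\qquad(j=1,2,3).
\end{equation}
Write $\Psi_e=\Psi_{d_e}(t_e-r)$. From \eqref{eq:gap},
\begin{equation}\label{eq:edge}
s_e-\theta|s_e|\ge\tfrac12g_e-b\Psi_e-\theta b|\Psi_e| .
\end{equation}
If $\bar\Phi$ denotes the mean of $\Phi_d(t)$ over the central edges, it follows that
\begin{equation}\label{eq:far}
W(v)\ge12M^2b\,\bigl(-\bar\Phi-O(\xi)\bigr).
\end{equation}
Central increments from different families differ by at most $1$. This leaves two cases.

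\emph{Stripes.}
Suppose two central increments of one family differ by at least $2$. Then all central increments of the other two families equal their midpoint, which is $O(1/M)$ by \eqref{eq:mean}. Up to errors $O(1/M)$, the first family takes the values $-1,0,1$ with frequencies $f/2,1-f,f/2$ for some $f\in[0,1]$. Each of the four pairs $(d,t)=(\pm1,\pm1)$ then has frequency $f/6$, and the remaining central edges have $(d,t)=(0,0)$. By \eqref{eq:phi},
\[
\bar\Phi=-5\bigl(1-\tfrac23f\bigr)+\tfrac f6\bigl(-7+9+7-\tfrac32\bigr)+O(1/M)\le-\tfrac5{12}+O(1/M).
\]
So $W(v)>0$ by \eqref{eq:far}.

\emph{Two values.}
Otherwise all central increments have the form $\ell+(y-1)/2$, for a single number $y$ and labels $\ell\in\{0,1\}$. By \eqref{eq:mean}, the label $1$ has frequency $(1-y)/2+O(1/M)$ in each family. In particular $|y|\le1+O(1/M)$. An edge with labels $\ell,\ell'$ has $d=\ell-\ell'$ and $t=y+\ell+\ell'-1+O(S)$. Every pair of central strips from different families contributes one central edge. Hence $\bar\Phi=G(y)+O(1/M)$, where
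\[
\begin{aligned}
4G(y)&=(1+y)^2\Phi_0(y-1)+(1-y^2)\bigl(\Phi_{-1}(y)+\Phi_1(y)\bigr)+(1-y)^2\Phi_0(y+1).
\end{aligned}
\]
For $|y|\le1$, with $a_+=\max(a,0)$, this equals
\[
-4y^2(6-y)+16(1-y^2)(y-\tfrac78)_++12(1-y^2)(-y-\tfrac{13}{24})_++12(1-y)^2(-y-\tfrac56)_+ .
\]
The first term is at most $-20y^2$. The sum of the others is at most $2$ on $[\frac78,1]$, at most $\frac72$ on $[-\frac56,-\frac{13}{24}]$, at most $10$ on $[-1,-\frac56]$, and zero elsewhere. It is thus at most $16y^2$, and $G(y)\le-y^2$. Put $\mu=y-r$. By \eqref{eq:far}, $W(v)>0$ if $|\mu|\ge\gamma$.

\emph{The remaining case, $|\mu|<\gamma$.}
The labels now have frequencies $\frac12+O(\gamma+\xi)$. No three consecutive central strips of one family have the same label. Suppose, for instance, that three have the label $1$. Together with any three consecutive central strips of another family, they are crossed by a chain of three edges, along which $|\sum d|\le1$. At least two of the latter strips must then have the label $1$. This forces a frequency of at least $\frac23-O(1/M)$, a contradiction.

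A noncentral strip shares edges of the patch with $M$ consecutive central strips of another family, and hence with strips of both labels. Its increment must be one of the same two values. Every edge of the patch therefore has a type in Table~\ref{tab:types}, with $t_e-r=k_e+\mu+O(S)$. The third condition gives
\begin{equation}\label{eq:lin}
\Psi_e=m_e\mu+O(\kappa|\mu|+S).
\end{equation}

We next show that $\mu\ne0$ forces gaps to open. For a vertex $i$ and a function $\varphi$ on the edges, let $\omega_i(\varphi)$ be the sum of $\varphi$ over the six rim edges around $i$ minus its sum over the six spokes. At a rim vertex of a regular hexagonal wheel, the two vectors along the rim add up to the vector along the spoke. So $\omega_i$ vanishes on the first-order changes in edge length produced by any displacement of the vertices. The numbers $s-d/3=\langle u,e_j\rangle/3$ are of this form. Hence $\omega_i(s)=\omega_i(d)/3\in\frac13\mathbb Z$. Since $S<\frac13$, we get $\omega_i(s)=0$.

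Let $a_j\in\{-1,0,1\}$ be the label of the strip $i_j$ of family $j$ minus the label of the strip $i_j-1$. On the four $j$-edges of the wheel, $\omega_i$ takes the mixed second difference with respect to the two strips. The formula for $m$ in Table~\ref{tab:types} gives
\[
\omega_i(m)=4(a_1a_2+a_2a_3+a_3a_1).
\]
If $a_2a_3\ne0$, the sum in parentheses is odd. In that case \eqref{eq:gap} and \eqref{eq:lin} show that the sum of $g$ over the wheel is at least
\[
|\omega_i(g)|\ge3b|\mu|-O(bS).
\]
Because no label occurs three times in a row, at least $M^2/5$ vertices with $|i_2|,|i_3|<M/2$ have $a_2a_3\ne0$. Their wheels consist of central edges, and an edge lies in four wheels. Thus
\begin{equation}\label{eq:pin}
Z:=\sum_ew_eg_e\ge\tfrac3{20}M^2b|\mu|-O_M(bS).
\end{equation}

The four values of $m$ sum to zero, so the mean of $m_e$ over the central edges is $O(\gamma+\xi)$. From \eqref{eq:edge} and \eqref{eq:lin},
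\[
W(v)\ge\tfrac12Z-O(\gamma+\xi)M^2b|\mu|-O_M(bS).
\]
Also, \eqref{eq:gap} and \eqref{eq:lin} give $S=O_M(Z+b|\mu|+bS)$, and so $S=O_M(Z+b|\mu|)$. Using \eqref{eq:pin}, and taking $\gamma$, $\xi$, and $b$ small in turn, we conclude that
\[
W(v)\ge\tfrac18Z+\tfrac1{100}M^2b|\mu| .
\]
If $W(v)=0$, then $Z=\mu=S=0$, and all the links are exact.
\end{proof}

\subsection{Global optimality}

\begin{definition}
A packing, periodic or not, is \emph{perfect} if it has no defects, it has no skew $L$-segments for any $L$, and all its links are exact.
\end{definition}

\begin{lemma}\label{lem:perfect}
\begin{enumerate}
\item If a perfect packing is invariant under a nonzero translation, then $\alpha$ is rational.
\item Two perfect packings that agree outside a bounded set are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Without defects, the $S_j$ are commuting bijections with $S_1S_2S_3=\mathrm{Id}$. An orbit is then indexed by $\Gamma$. The piecewise linear map $x^0(i)\mapsto y_i$ differs from the identity by a map with Lipschitz constant $O(\eta)$, so it is a bijection of $\Pi$. The triangles of the orbit thus cover the plane and leave no room for another body. Hence $\Gamma$ indexes the whole packing.

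Since $s=0$, the lift $z_j$ depends only on $i_j$. Its increments are the numbers $(t\pm d)/2$, which lie in $\{-\alpha,1-\alpha\}$. A sum of $L$ consecutive increments has the form $(T\pm U)/2$, and is bounded independently of $L$. A nonzero period shifts $\Gamma$ by a nonzero vector, so it makes one of the three sequences of increments periodic. That sequence has mean zero. Therefore $\alpha$ is the frequency of the value $1-\alpha$ in it, and is rational.

For the second part, the distant bodies are connected by links common to both packings, so the two indexings can be chosen to agree outside a bounded set. Every line $i_j=n$ leaves that set. The lifts therefore agree everywhere, and they determine the packings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $T_0,\kappa,\theta,M$ as above. Fix $\eta$ so that $C\eta\le\theta/2$ in Lemma~\ref{lem:area}. For small $\varepsilon$, Lemmas~\ref{lem:area} and~\ref{lem:scales} show that a periodic packing satisfies
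\[
A-3N\ge\frac c2D+\varepsilon\sum_{\rm links}f_e+\frac{\varepsilon^2}{12}\sum_L\frac{N_L}{L^2},\qquad f_e=s_e-\theta|s_e|+\frac\varepsilon{12}(t_e^2-T_0^2)_+ .
\]
We have $s\ge-Cb(1+|t|)$ and $b\le\varepsilon$. Hence $f_e\ge-C_1b$ for an absolute constant $C_1$.

A body with no defect within $O(M)$ links has a patch, so all but $O_M(D)$ bodies have one. Let $w_*$ be the total weight of the edges of one direction in a patch. A link receives total weight at most $w_*$ from all patches together. Summing the nonnegative numbers $f_e+C_1b$ over patches gives
\[
\sum_{\rm links}f_e\ge\frac1{w_*}{\sum_v}'\,W(v)-O_M(bD)-O(bN_{2M}),
\]
where the primed sum is over the bodies having a patch whose axis is not skew. For small $\varepsilon_0$ and $\beta$, both errors can be absorbed, and we obtain
\begin{equation}\label{eq:final}
A-3N\ge\frac c4D+\frac\varepsilon{w_*}{\sum_v}'\,W(v)+\frac{\varepsilon^2}{24}\sum_L\frac{N_L}{L^2}.
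\end{equation}
By Lemma~\ref{lem:patch}, every term is nonnegative. Thus $A\ge3N$, with equality only for a perfect packing. By Lemma~\ref{lem:perfect}, equality requires $\alpha$ to be rational.

Given an arbitrary packing and a square, we may repeat periodically the bodies contained in the square. Their number is therefore at most one third of its area, and so $\dT(K)\le|K|/3$. The packings of Section~\ref{sec:sturm} supply the remaining assertions.
\end{proof}

\section{Calculations}

\subsection{Dodecagons}

Let $|1-2\alpha|\le\kappa$. Define $K_\alpha$ by letting $2K_\alpha$ be the set of $x\in\Pi$ such that, for $j=1,2,3$,
\begin{equation}\label{eq:dodec}
\begin{aligned}
x_j&\le2+\frac\varepsilon3-\varepsilon b\,\Phi_{-1}\Bigl(\frac{x_{j+1}-x_{j+2}}\varepsilon-r\Bigr),\\
-x_j&\le2-\frac\varepsilon3-\varepsilon b\,\Phi_{1}\Bigl(\frac{x_{j+2}-x_{j+1}}\varepsilon-r\Bigr).
\end{aligned}
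\end{equation}
These amount to twelve linear inequalities. For small $\varepsilon$ and $b/\varepsilon$, the body $K_\alpha$ is a threefold symmetric dodecagon. It is obtained from $H$ by moving the sides alternately out and in, and bending each of them slightly near its midpoint.

On $3H$, the right sides of \eqref{eq:dodec} differ from $2$ by at most $\varepsilon/3+O(b)$. So the inclusions in the first condition hold strictly. By construction, $\Psi_{\pm1}=\Phi_{\pm1}$. Since $C_0=\frac12(C_{-1}+C_1)$, the remaining profile is found by minimizing $\frac12(\Phi_{-1}(t')+\Phi_1(t''))$ subject to $t'+t''=2t$. We have
\[
\Phi_{-1}(t')\ge\max(7t'-14,\,-5t'-\tfrac72),\qquad\Phi_1(t'')=\max(7t'',\,-5t''-\tfrac{13}2),
\]
so the minimum is at least $\Phi_0(t)$. Equality holds at $t'=\frac78$, and for $|\varepsilon t|\le\frac23$ the two corresponding points do lie on the boundaries of $C_{-1}$ and $C_1$. Thus $\Psi_0=\Phi_0$, and Conditions~\ref{cnd} hold.

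A double lattice packing is periodic, and $\dL$ is attained, by Mahler's compactness theorem. Theorem~\ref{thm:main} now gives:

\begin{theorem}\label{thm:dodec}
If $\varepsilon$ and $b/\varepsilon$ are small enough, then $\dT(K_\alpha)=|K_\alpha|/3$. If $\alpha$ is irrational, no periodic packing attains this density, and $\dT(K_\alpha)>\dL(K_\alpha)$.
\end{theorem}

Both densities are continuous in the Hausdorff metric. The inequality $\dT>\dL$ therefore holds on an open set of planar convex bodies, with no assumption of symmetry.

\subsection{General bodies with threefold symmetry}

The third condition includes four equations, $\Psi_d(k)=0$. We also have four parameters with which to satisfy them: the size and orientation of the body, $\varepsilon$, and $\alpha$.

\begin{theorem}\label{thm:open}
Let $\varepsilon_*$ and $b/\varepsilon_*$ be small, and let $P$ be the dodecagon $K_{1/2}$ with these parameters. Then $P$ has a neighborhood $\mathcal U$ among threefold symmetric convex bodies with the following property. For $K\in\mathcal U$ there are a similarity $\lambda$ and numbers $\varepsilon,\alpha$, depending continuously on $K$, for which $\lambda^{-1}K$ satisfies the hypotheses of Theorem~\ref{thm:main}. The function $\alpha(K)$ is not constant on any nonempty open subset of $\mathcal U$.
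\end{theorem}

\begin{proof}
Let $\lambda$ range over orientation-preserving linear similarities, and use the coordinates $X=x_1$, $Y=x_2-x_3$. For each row of Table~\ref{tab:types}, let $c_{d,k}$ be the point $(X,Y)=(2-\varepsilon d/3,\,\varepsilon(r+k))$. We wish to solve
\begin{equation}\label{eq:contacts}
\|\lambda c_{d,k}\|_{C_d(K)}=1\qquad\text{for all four rows},
\end{equation}
where $\|\cdot\|_{C}$ is the gauge function of $C$. For $K=P$, one solution is $(\lambda,\varepsilon,r)=(\mathrm{Id},\varepsilon_*,0)$. Near $c_{d,k}$, the boundary of $C_d(P)$ is a line $X+bmY=\text{const}$.

We linearize at this solution. An infinitesimal similarity moves $(X,Y)$ by $(\xi X-\omega Y,\,\xi Y+3\omega X)$. Let $\dot\varepsilon$ and $\dot r$ be the variations of $\varepsilon$ and $r$, and make the invertible change of variables from $(\xi,\omega,\dot\varepsilon,\dot r)$ to
\[
a=2\xi/\varepsilon_*,\qquad\omega,\qquad\nu=\xi+\dot\varepsilon/\varepsilon_*,\qquad q=b\dot r+6(b/\varepsilon_*)\omega .
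\]
The linearized equations are $a-\nu d/3-\omega k+mq+bm(\nu k-\omega d)=0$. Without the last term, which is small, they read
\[
a+\omega-5q=0,\qquad a-\omega+7q=0,\qquad a+\nu/3-9q=0,\qquad a-\nu/3+7q=0 .
\]
The first two give $a+q=0$ and the last two give $a-q=0$, so the system is nonsingular. If $\dot r=0$, then $q$ is a small multiple of $\omega$, and the first, second, and fourth equations are already nonsingular in $a,\omega,\nu$.

Convex functions that converge uniformly to an affine function differ from it, on compact subsets of the interior of the domain, by functions whose Lipschitz constants tend to zero. Apply this to the gauge functions as $K\to P$. The contraction principle then gives two facts in a fixed small neighborhood of the initial parameters, for all $K$ near $P$.
\begin{enumerate}
\item[(a)] The system \eqref{eq:contacts} has a unique solution, which is continuous in $K$.
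\item[(b)] For fixed $\alpha$, the three equations with $d\ne-1$ have at most one solution $(\lambda,\varepsilon)$.
\end{enumerate}
As $K\to P$, the profiles $\Psi_d$ of $\lambda^{-1}K$ approach $\Phi_d$ uniformly. They are convex and satisfy $\Psi_d(k)=0$. The same remark on Lipschitz constants shows that Conditions~\ref{cnd} hold for $K$ near $P$.

Suppose that $\alpha$ is constant on an open set, and take a strictly convex $K$ in that set. The point $p=\frac12\lambda c_{-1,0}$ lies on the boundary of $K$. The other three points $\lambda c_{d,k}$ have the form $-2p'$ or $p''-p'$ with $p',p''\in\partial K$. None of the points $p',p''$ is $p$ or one of its two rotated copies. Indeed, each $p'$ has an outer normal close to the direction $-e_1$. Each $p''$ has an outer normal close to that of an edge of $P$ with $m=-5$ or $m=7$, whereas all outer normals at $p$ are close to that of the edge with $m=-9$.

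Cut off three tiny congruent caps at $p$ and its rotated copies. For the new body, the old parameters still solve the three equations with $d\neq-1$, but they no longer solve the fourth. The new solution of \eqref{eq:contacts} has the same $\alpha$ by assumption, which contradicts (b).
\end{proof}

The level sets of $\alpha$ are thus closed and nowhere dense in $\mathcal U$. Hence $\alpha(K)$ is irrational on a residual subset of $\mathcal U$, which is dense by Baire's theorem. By (a), the dodecagons $K_\alpha$ near $P$ have slope $\alpha$. Together with Theorem~\ref{thm:main}, this proves the planar statements of the introduction.

\subsection{Prisms}

The horizontal sections of a periodic packing in space need not be periodic, so the passage to three dimensions requires an argument.

\begin{theorem}
Let $K$ satisfy the hypotheses of Theorem~\ref{thm:main} with $\alpha$ irrational. Then $\dT(K\times[0,1])=\dT(K)$, and no periodic packing attains this density. In particular,
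\[
\dT(K\times[0,1])>\dL(K\times[0,1]).
\]
\end{theorem}

\begin{proof}
For a height $h$, let $\mathcal P_h^+$ and $\mathcal P_h^-$ be the planar packings formed by the bases of the prisms whose bottom heights lie in $(h-1,h]$ and in $[h-1,h)$ respectively. Integrating the planar bound over $h$ gives $\dT(K\times[0,1])\le|K|/3$. Stacking layers gives equality.

Suppose that a packing with period lattice $\Lambda$ attains this density. We claim that every $\mathcal P_h^\pm$ is perfect. If one is not, it contains a defect, a skew segment, or a patch with nonskew axis and $W(v)>0$. Such a feature is determined by a bounded part of the section, so it persists for an interval of heights. It also recurs at all its translates by $\Lambda$.

Take a square $Q$ of side $R$, and let $N(h)$ count the bodies of $\mathcal P_h^+$ contained in $Q$. Apply \eqref{eq:final} to the periodic repetition of these bodies. Each occurrence of the feature away from the boundary of $Q$ contributes a fixed positive amount. For some $c'>0$ and all large $R$, we get
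\[
\int_0^R\bigl(|Q|-3N(h)\bigr)\,dh\ge c'R^3 .
\]
The density is then less than $|K|/3$, and the claim follows.

By the first part of Lemma~\ref{lem:perfect}, $\Lambda$ contains no nonzero horizontal vector. Hence only finitely many prisms begin or end at any given height. By the second part, $\mathcal P_h^+=\mathcal P_h^-$ for all $h$. Every prism is therefore continued above and below by a prism with the same base, and the section does not depend on the height. This section is invariant under the horizontal component of every vector of $\Lambda$. Some such component is nonzero, contradicting the first part of Lemma~\ref{lem:perfect}.
\end{proof}

The question of Bezdek and Kuperberg thus has a negative answer, with a prism over a dodecagon as a counterexample.

\end{document}
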